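\documentclass[twoside]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Ce}{{\mathbb C}}
\newcommand{\Ne}{{\mathbb N}}
\newcommand{\Ze}{{\mathbb Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aff}{Aff}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Sofic Approximations of Lie Algebras}
\author{Claude}
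\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lie algebra over every field is sofic, and that
its universal enveloping algebra is linear sofic.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro:sec}

Taking traces shows that no two complex matrices satisfy the
Heisenberg relation $pq-qp=1$. But differentiation and multiplication
by $x$, truncated to polynomials of degree less than $n$, satisfy it
up to an error of rank one, and for large $n$ this is a negligible
fraction of the dimension. One may ask which algebraic structures have
matrix models of this kind. For groups modelled by permutations this
is the notion of soficity, due to Gromov \cite{Gromov99} and Weiss
\cite{Weiss00}. Arzhantseva and P\u{a}unescu \cite{AP17} introduced the
version for the rank metric, both for groups and for associative
algebras, and Cinel \cite{Cinel22} carried it over to Lie algebras.

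Let $k$ be a field. Associative $k$-algebras and their homomorphisms
will be unital, and $\otimes$ means $\otimes_k$. We write $U(\g)$ for
the universal enveloping algebra of a Lie algebra $\g$.

\begin{definition} \label{sofic:def}
For $a\in M_n(k)$ put $\rk(a)=\operatorname{rank}(a)/n$. Given positive
integers $(n_j)_{j\in J}$ and an ultrafilter $\omega$ on $J$, put
$\rk((a_j))=\lim_{j\to\omega}\rk(a_j)$ on $\prod_jM_{n_j}(k)$. The
quotient of this product by the ideal of elements of rank $0$ is a
\emph{rank ultraproduct}.

An associative algebra is \emph{linear sofic} if it embeds in a rank
ultraproduct. A Lie algebra is \emph{sofic} if it embeds in a rank
ultraproduct equipped with the commutator bracket. We call an
embedding \emph{full} if every nonzero element goes to an element of
rank $1$, or equivalently to an invertible element.
\end{definition}

Amenable algebras without zero divisors are linear sofic \cite{AP17}.
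Cinel showed that Lie algebras of subexponential growth are sofic, and
that in characteristic zero $\g$ is sofic if and only if $U(\g)$ is
linear sofic \cite{Cinel22}. In the other direction, linear sofic
algebras are stably finite, so $k\langle a,b\rangle/(ab-1)$ is not
linear sofic. Greenfeld \cite{Greenfeld22} found algebras that are not
linear sofic although they are finitely generated and satisfy a
polynomial identity. Whether every Lie algebra is sofic is the
counterpart of the question of Gromov and Weiss for groups, and to our
knowledge it has remained open over every field. The difficulty is
that a finitely generated Lie algebra may have exponential growth and
no nonzero finite dimensional representation. We answer the question
affirmatively.

\begin{theorem} \label{main:thm}
Let $\g$ be a Lie algebra over an arbitrary field $k$. Then $U(\g)$
has a full embedding in a rank ultraproduct, whose index set can be
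taken countable when $\g$ has countable dimension. In particular $\g$
is sofic and $U(\g)$ is linear sofic.
\end{theorem}

The proof starts from Li's construction of strict quantizations of
almost Poisson manifolds \cite{Li03}. Li doubles the cotangent space
to make it symplectic, attaches Heisenberg generators to the double,
and produces an arbitrary bracket from perturbations of size
$\hbar^{1/2}$ that are linear in these generators. The only relation
that has to be represented asymptotically is then the Heisenberg
relation. We make the same reduction, with rank in place of the
operator norm. For this the perturbation has to be continued to all
orders, in such a way that each coefficient involves only finitely
many generators.

The method applies to many filtered algebras, but it is easiest to see
for enveloping algebras. So we prove Theorem~\ref{main:thm} directly
in Section~\ref{Lie:sec}, and treat the general case in
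Section~\ref{filtered:sec}. There we show that Cohn's division ring of
$U(\g)$ is linear sofic, that restricted enveloping algebras are stably
finite, and that Vol\v{c}i\v{c}'s conjectured rank Nullstellensatz
holds for Lie relations. In Section~\ref{aff:sec} we embed every
complex Lie algebra of countable dimension in the algebra of operators
affiliated with any $\mathrm{II}_1$ factor, building on a recent
theorem of Thom and Wang \cite{TW26}. The matrices behind all our
soficity results come from one statement about the Heisenberg
relations (Theorem~\ref{asym:thm}), whose proof is left to
Section~\ref{asym:sec}.

\section{Approximations of Enveloping Algebras}
\label{Lie:sec}

We begin by explaining where the construction comes from. Let
$v_1,\dots,v_d$ be a basis of a real Lie algebra $\g$, and let
$\mu\in\g^*$. Up to normalization, Li's quantization of $\g^*$
\cite[Example 3.8]{Li03} sends the linear function $v_i$, in the fibre
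over $\mu$, to
\[
\mu(v_i)+\hbar^{1/2}\Big(x_i+\frac12\sum_j\mu([v_i,v_j])\,\partial_j\Big),
\]
where the $x_i$ and $\partial_j$ satisfy the Heisenberg relations
asymptotically. Because of the doubling, the terms of order
$\hbar^{1/2}$ are linearly independent even where the bracket
vanishes. So we may take $\mu=0$. Dividing by $\hbar$ and writing
$t=\hbar^{1/2}$, we are led to look for a representation of the form
\begin{equation} \label{ansatz:eq}
v_i\longmapsto t^{-1}x_i+\pi_1(v_i)+t\,\pi_2(v_i)+\cdots.
\end{equation}
Each $x_i$ has its own conjugate variable, and this will let us cancel
the error at every order.

Multiplying by a small scalar does not lower the rank, so we cannot
take $t$ to be a number. We shall replace it by the nilpotent shift of
size $N$, which is invertible up to an error of rank one. The $n$-th
power of this shift has normalized rank $1-n/N$. This is why the first
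order does not suffice.

Now let $k$ be arbitrary. Define operators $\partial^{(b)}$, $b\ge 0$,
on $k[x]$ by $\partial^{(b)}x^n=\binom nb x^{n-b}$, and put
$\partial^{(-1)}=0$. Then
\[
\partial^{(0)}=1,\qquad
[\partial^{(b)},x]=\partial^{(b-1)},\qquad
\partial^{(a)}\partial^{(b)}=\tbinom{a+b}{a}\partial^{(a+b)}.
\]
The operators $x^a\partial^{(b)}$ form a basis of an algebra $\cW$,
which in characteristic zero is the Weyl algebra. Let
$\cW_\infty=\bigcup_n\cW^{\otimes n}$, let $P=k[x_1,x_2,\dots]$, and let
$F$ be the field of fractions of $P$. Then $\cW_\infty$ is free, as a
left and as a right $P$-module, on the elements
$\partial^{(\beta)}=\prod_i\partial_i^{(\beta_i)}$, where $\beta$ runs
over the finitely supported multi-indices. For $f\in P$ the map
$[f,\cdot\,]$ is locally nilpotent on $\cW_\infty$. Hence
$P\setminus\{0\}$ is an Ore set, and the localization is
\[
\cD=\bigoplus_\beta F\,\partial^{(\beta)}.
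\]
Write $\delta_i=[x_i,\cdot\,]$. These operators on $\cD$ commute, and
\begin{equation} \label{delta:eq}
\delta_i(f\partial^{(\beta)})=-f\partial^{(\beta-e_i)}
\qquad (f\in F),
\end{equation}
where $e_i$ is the $i$-th unit multi-index and the right side is $0$
if $\beta_i=0$.

\begin{lemma} \label{Koszul:lemma}
For every $d$ and every vector space $V$, the Koszul cochain complex of
$\delta_1,\dots,\delta_d$ on $V\otimes\cD$ is exact in positive
degrees. In particular, if $b_1,\dots,b_d\in\cD$ satisfy
$\delta_lb_i=\delta_ib_l$ for all $i,l\le d$, then there is $c\in\cD$
with $\delta_ic=b_i$ for all $i\le d$.
\end{lemma}
\begin{proof}
Let $V_i$ be the $k$-span of the $\partial_i^{(b)}$. By
(\ref{delta:eq}) the complex is the tensor product of a vector space
with the two-term complexes $\delta_i:V_i\to V_i$, $1\le i\le d$. Each
of these maps is onto, so the K\"unneth formula gives the result.
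\end{proof}

We call an algebra $\cE$ \emph{matricial} if it is the union of a
sequence of unital inclusions
$M_{r_1}(k)\subseteq M_{r_2}(k)\subseteq\cdots$. In this section only
$\cE=k$ is needed. For an algebra $B$, let $B((t))$ be the algebra of
Laurent series in a central variable $t$ with finitely many negative
powers. A series is invertible if its lowest nonzero coefficient is.

\begin{theorem} \label{asym:thm}
For every matricial algebra $\cE$, the algebra $(\cE\otimes\cD)((t))$
embeds in a rank ultraproduct with countable index set.
\end{theorem}

We postpone the proof to Section~\ref{asym:sec}, and turn to the series
(\ref{ansatz:eq}).

\begin{proposition} \label{Lie:prop}
Let $\g$ be a Lie algebra with a finite or countable basis
$v_1,v_2,\dots$. There is a Lie homomorphism $\rho:\g\to\cD((t))$ with
$\rho(v_i)\in t^{-1}x_i+\cD[[t]]$ for all $i$.
\end{proposition}
\begin{proof}
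We construct linear maps $\pi_n:\g\to\cD$, with $\pi_0(v_i)=x_i$, such
that for $\pi=\sum_nt^n\pi_n$ the alternating form
\[
\Omega(u,v)=[\pi(u),\pi(v)]-t\,\pi([u,v])
\]
vanishes. Then $\rho=t^{-1}\pi$ is as required.

Let $n\ge1$. Suppose that $\pi=\sum_{l<n}t^l\pi_l$ has been chosen with
$\Omega\equiv0\bmod t^n$. For $n=1$ this holds because the $x_i$
commute. Let $E_{ij}$ be the coefficient of $t^n$ in $\Omega(v_i,v_j)$.
The Jacobi identities in $\cD[t]$ and in $\g$ give
\[
\sum_{\rm cyc}[\pi(u),\Omega(v,w)]
=-t\sum_{\rm cyc}[\pi(u),\pi([v,w])]
=-t\sum_{\rm cyc}\Omega(u,[v,w]).
\]
The right side is divisible by $t^{n+1}$. Hence
\begin{equation} \label{Bianchi:eq}
\delta_iE_{jl}+\delta_jE_{li}+\delta_lE_{ij}=0.
\end{equation}

We claim that there are $c_1,c_2,\ldots\in\cD$ with
\begin{equation} \label{correct:eq}
\delta_ic_j-\delta_jc_i=-E_{ij}\qquad\mbox{for all }i,j.
\end{equation}
Take $c_1=0$. Suppose that $c_1,\dots,c_{j-1}$ satisfy those equations
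in which both indices are less than $j$. Put $b_i=\delta_jc_i-E_{ij}$
for $i<j$. For $i,l<j$ we get from (\ref{Bianchi:eq}) that
\[
\delta_lb_i-\delta_ib_l
=-\delta_jE_{li}-\delta_lE_{ij}-\delta_iE_{jl}=0.
\]
Lemma~\ref{Koszul:lemma} provides $c_j$ with $\delta_ic_j=b_i$ for all
$i<j$. Since $E$ is alternating, this proves the claim.

Put $\pi_n(v_i)=c_i$. Modulo $t^{n+1}$, adding $t^n\pi_n$ to $\pi$
changes $\Omega(v_i,v_j)$ by $t^n(\delta_ic_j-\delta_jc_i)$. By
(\ref{correct:eq}) the new $\Omega$ vanishes modulo $t^{n+1}$.
\end{proof}

\begin{remark}
The induction on $n$ is of the kind used by Fedosov \cite{Fedosov94}.
For finite dimensional $\g$ in characteristic zero there is a closed
formula for such a series \cite{DMSS07}. Its coefficients are sums over
the whole basis of $\g$, so in infinite dimensions they need not lie in
$\cD$. Above, $c_j$ is subject to only $j-1$ equations, and this is
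what keeps it in $\cD$.
\end{remark}

\begin{lemma} \label{local:lemma}
Suppose that every finite subset of an algebra $A$ lies in a subalgebra
that has a full embedding in a rank ultraproduct. Then $A$ has one.
\end{lemma}
\begin{proof}
Let $Q\subseteq A\setminus\{0\}$ be finite and let $\varepsilon>0$.
Lift a full embedding of a subalgebra containing $Q$ to a unital linear
map into the product of the matrix algebras. Take a suitable coordinate
and extend it linearly to $A$. This gives a unital linear map
$\psi:A\to M_n(k)$ with
\[
\rk(\psi(ab)-\psi(a)\psi(b))<\varepsilon,\qquad
\rk(\psi(a))>1-\varepsilon\qquad(a,b\in Q).
\]
Now take an ultrafilter on the directed set of pairs $(Q,\varepsilon)$
that contains all the tails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}]
By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $U(\g)$ is the directed
union of the enveloping algebras of the finitely generated subalgebras
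of $\g$. So by Lemma~\ref{local:lemma} we may assume that $\g$ has
countable dimension. Extend the map of Proposition~\ref{Lie:prop} to a
homomorphism $\rho:U(\g)\to\cD((t))$. Write a nonzero $a\in U(\g)$ as a
combination $\sum_\alpha a_\alpha v^\alpha$ of ordered monomials, and
let $d$ be its degree. The lowest term of $\rho(a)$ is
$t^{-d}\sum_{|\alpha|=d}a_\alpha x^\alpha$. Its coefficient is a nonzero
element of $F$, so $\rho(a)$ is invertible. Composing $\rho$ with the
embedding of Theorem~\ref{asym:thm} gives a full embedding.
\end{proof}

\section{Approximations of Filtered Algebras}
\label{filtered:sec}

By a \emph{filtered algebra} we mean an algebra $A$ with increasing
subspaces $(A_i)_{i\in\Ze}$ such that $1\in A_0$,
$A_iA_j\subseteq A_{i+j}$, $\bigcup_iA_i=A$ and $\bigcap_iA_i=0$. Put
$\gr A=\bigoplus_iA_i/A_{i-1}$. In Section~\ref{Lie:sec} this was a
polynomial ring. Matrix coefficients allow us to pass to towers of
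finite extensions.

\begin{definition} \label{adm:def}
A nonzero algebra $S$ is \emph{admissible} if it has a localization
$K$, at a multiplicative set of central non-zero-divisors, of the
following form. There are subalgebras $L_1\subseteq L_2\subseteq\cdots$
with union $K$, integers $0\le d_1\le d_2\le\cdots$, and algebraically
independent central elements $x_i$ of $K$ such that

(1) $L_n$ contains the field $F_n=k(x_1,\dots,x_{d_n})$ and is finite
dimensional over it,

(2) $L_{n+1}$ is a free left module over $F_{n+1}\otimes_{F_n}L_n$.
\end{definition}

\begin{example} \label{domain:eg}
A commutative domain of countable dimension is admissible. Let
$K=k(a_1,a_2,\dots)$ be its field of fractions, and let
$L_n=k(a_1,\dots,a_n)$. Let the $x_i$ be those $a_n$ that are
transcendental over $L_{n-1}$, and let $d_n$ be the transcendence degree
of $L_n$. Then $F_{n+1}\otimes_{F_n}L_n$ is the field $L_n$ or the field
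$L_{n+1}$, so (2) holds.
\end{example}

\begin{example} \label{nil:eg}
Let $\Lambda$ be an exterior algebra, or a truncated polynomial algebra
$k[y_1,y_2,\dots]/(y_1^p,y_2^p,\dots)$, on at most countably many
generators. A polynomial ring over $\Lambda$ in at most countably many
central variables is admissible. Take $L_n=F_n\otimes\Lambda_n$, where
$F_n$ is generated by the first $n$ variables and $\Lambda_n$ by the
first $n$ generators (or by all of them, if there are fewer).
\end{example}

We write $H^*(S,B)$ for the Hochschild cohomology over $k$ of $S$ with
coefficients in a bimodule $B$. If $K$ is a central localization of $S$
and $B$ is a $K$-bimodule, then
\begin{equation} \label{loc:eq}
H^*(S,B)\cong H^*(K,B).
\end{equation}
Indeed, tensoring the bar resolution of $S$ with $K$ on both sides gives
a free bimodule resolution of $K$.

\begin{lemma} \label{H2:lemma}
Let $S$ and $K$ be as in Definition~\ref{adm:def}. There are a matricial
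algebra $\cE$ and an embedding $\lambda:K\to\cB=\cE\otimes\cD$ such that
$H^2(S,\cB)=0$.
\end{lemma}
\begin{proof}
Regard each $F_n$ as a subfield of $F$. Choose $F_n$-bases of $L_n$
inductively: if $(u_i)$ is the basis of $L_n$, and $(g_j)$ is a basis of
the free module in Definition~\ref{adm:def}(2), take $(u_ig_j)$ for
$L_{n+1}$. The left regular representations
$\lambda_n:L_n\to M_{r_n}(F_n)$ then satisfy
$\lambda_{n+1}(a)=\lambda_n(a)\otimes1$ for $a\in L_n$. They combine to
an embedding $\lambda:K\to\cE\otimes F$, where
$\cE=\bigcup_nM_{r_n}(k)$.

Fix $n$ and put $r=r_n$. We show that $H^i(L_n,\cB)=0$ for $i>0$. We
have $\cB=M_r(\cB')$ with $\cB'=\cE'\otimes\cD$, where $\cE'$ is the
commutant of $M_r(k)$ in $\cE$. The Hochschild cohomology of
$k[x_1,\dots,x_{d_n}]$ is computed by the Koszul complex of
$\delta_1,\dots,\delta_{d_n}$. So Lemma~\ref{Koszul:lemma} and
(\ref{loc:eq}) give $H^i(F_n,\cB')=0$ for $i>0$.

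Let $V$ and $V'$ be the spaces of columns and of rows of length $r$ over
$F_n$. Through $\lambda_n$ they are a left and a right $L_n$-module. A
cochain $\psi:L_n^{\otimes i}\to M_r(\cB')$ is the same thing as a map
of $F_n$-bimodules
\[
V'\otimes L_n^{\otimes i}\otimes V\to\cB',\qquad
v'\otimes a\otimes v\mapsto v'\psi(a)v.
\]
The Hochschild differential corresponds to the differential of the bar
complex $V'\otimes L_n^{\otimes\bullet}\otimes V$, which computes
$\operatorname{Tor}^{L_n}(V',V)$. The terms of this complex are free
$F_n$-bimodules. Since $V\cong L_n$ is a free module, the complex is a
resolution of $V'\otimes_{L_n}V$. As $F_n\subseteq L_n$ acts by scalar
matrices, the latter bimodule is a sum of $r$ copies of $F_n$.
Therefore
\[
H^i(L_n,\cB)\cong H^i(F_n,\cB')^{\oplus r}=0\qquad(i>0).
\]

Now let $E$ be a $2$-cocycle on $K$. On each $L_n$ it is the coboundary
of some $\psi_n:L_n\to\cB$. The difference $\psi_{n+1}-\psi_n$ is a
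derivation on $L_n$, hence equals $[b,\lambda(\cdot)]$ for some
$b\in\cB$. Subtracting this inner derivation from $\psi_{n+1}$,
successively for $n=1,2,\dots$, we make $\psi_{n+1}$ extend $\psi_n$.
Thus $H^2(K,\cB)=0$, and (\ref{loc:eq}) completes the proof.
\end{proof}

\begin{theorem} \label{filtered:thm}
Let $A$ be a filtered algebra.

(1) If $\gr A$ is admissible, then $A$ embeds in $(\cE\otimes\cD)((t))$
for some matricial algebra $\cE$. Hence $A$ is linear sofic.

(2) If $\gr A$ is a commutative domain, of any dimension, then $A$ has a
full embedding in a rank ultraproduct.
\end{theorem}
\begin{proof}
(1) Let $S=\gr A$, and take $\lambda$ and $\cB$ from
Lemma~\ref{H2:lemma}. In the Rees algebra
$\tilde A=\bigoplus_iA_it^i\subseteq A[t,t^{-1}]$ the element $t$ is a
central non-zero-divisor, and $\tilde A/t\tilde A=S$. So a linear
section $S\to\tilde A$ identifies the $t$-adic completion of $\tilde A$
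with $S[[t]]$, equipped with an associative product $*$ that reduces to
the product of $S$ modulo $t$.

We lift $\lambda$ by the usual argument of deformation theory
\cite{Gerstenhaber64}. Let $\pi=\sum_{l<n}t^l\pi_l$, where the
$\pi_l:S\to\cB$ are linear and $\pi_0=\lambda$, and extend $\pi$ to
$S[[t]]$ coefficientwise. Suppose that
$\Omega(a,b)=\pi(a)\pi(b)-\pi(a*b)$ vanishes modulo $t^n$, as it does
for $n=1$. Associativity gives
\[
\pi(a)\Omega(b,c)-\Omega(a*b,c)+\Omega(a,b*c)-\Omega(a,b)\pi(c)=0.
\]
So the coefficient $E:S\times S\to\cB$ of $t^n$ in $\Omega$ is a
Hochschild cocycle. Choose $\pi_n$ with
\[
\lambda(a)\pi_n(b)-\pi_n(ab)+\pi_n(a)\lambda(b)=-E(a,b).
\]
Adding $t^n\pi_n$ to $\pi$ makes $\Omega$ vanish modulo $t^{n+1}$. In
the limit we obtain a multiplicative $k[t]$-linear map
$\pi:\tilde A\to\cB[[t]]$ lifting $\lambda$. It is unital, because
$\pi(1)$ is an invertible idempotent.

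Put $\rho(a)=t^{-i}\pi(at^i)$ for $a\in A_i$. This does not depend on
$i$, and defines a homomorphism $A\to\cB((t))$. If
$a\in A_i\setminus A_{i-1}$ has class $\bar a$ in $A_i/A_{i-1}$, then
the lowest term of $\rho(a)$ is $t^{-i}\lambda(\bar a)\ne0$. So $\rho$
is injective, and Theorem~\ref{asym:thm} applies.

(2) The hypothesis passes to subalgebras with the induced filtration. By
Lemma~\ref{local:lemma} we may assume that $A$ has countable dimension.
Apply (1), with $K$ the field in Example~\ref{domain:eg}. For $a\ne0$
the element $\lambda(\bar a)$ is invertible, and hence so is $\rho(a)$.
\end{proof}

\begin{remark}
It is not enough that $\gr A$ be commutative. Any algebra $A$ can be
filtered by $A_{-1}=0$, $A_0=k$ and $A_1=A$, and then $\gr A$ is
commutative.
\end{remark}

Cohn \cite{Cohn61} embedded $U(\g)$ in a division ring $D(\g)$. The
function $-\deg$ extends to a $\Ze$-valued valuation $\nu$ on $D(\g)$,
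and the fractions $ab^{-1}$ with $a,b\in U(\g)$ are dense for $\nu$; see
also \cite{Lichtman95}. Elek \cite[Section 5]{Elek15} discusses the
soficity of division rings over finite fields, and lists the amenable
ones and the free field as examples.

\begin{corollary}
For every Lie algebra $\g$, the division ring $D(\g)$ is linear sofic.
\end{corollary}
\begin{proof}
Filter $D(\g)$ by the subspaces $\{a:\nu(a)\ge-i\}$. The graded algebra
is a domain. By density its homogeneous elements are fractions of
homogeneous elements of $\gr U(\g)$, so it is commutative. Apply
Theorem~\ref{filtered:thm}(2).
\end{proof}

Restricted enveloping algebras may have zero divisors. The next result
includes the analogue for them of Kaplansky's direct finiteness
conjecture for group algebras.

\begin{corollary}
Let $A$ be the restricted enveloping algebra of a restricted Lie algebra
$\g$, or the enveloping algebra of a Lie superalgebra $\g$ in
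characteristic other than $2$ and $3$. If $\g$ has countable dimension,
then $A$ is linear sofic. In any dimension, $ab=1$ implies $ba=1$ for
$a,b\in M_n(A)$.
\end{corollary}
\begin{proof}
In countable dimension the PBW theorem shows that $\gr A$ is as in
Example~\ref{nil:eg}, so Theorem~\ref{filtered:thm}(1) applies. The last
assertion involves only a finitely generated subalgebra of $\g$. It
holds in a rank ultraproduct, since $1-ab$ and $1-ba$ have the same rank
for square matrices over $k$.
\end{proof}

Vol\v{c}i\v{c} \cite[Conjecture 6.2]{Volcic24} proposed that membership
in a two-sided ideal $(f_1,\dots,f_l)$ of a free algebra is detected by
ranks of matrix values. The pair $1-z_1z_2$, $1-z_2z_1$ shows that some
restriction on the $f_i$ is needed; see also \cite{YY26}. We obtain his
statement for all Lie relations, with constant terms allowed.

\begin{corollary}
Let each of $f_1,\dots,f_l\in k\langle z_1,\dots,z_d\rangle$ be the sum
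of a Lie polynomial and a constant, and let $I$ be the ideal they
generate. If $g\notin I$, then for every $\varepsilon>0$ there are $n$
and $Z\in M_n(k)^d$ with
\[
\max_i\rk f_i(Z)<\varepsilon,\qquad \rk g(Z)>1-\varepsilon.
\]
Consequently $g\in I$ if and only if there is a constant $C$ with
$\rk g(Z)\le C\max_i\rk f_i(Z)$ for all tuples $Z$ of all sizes.
\end{corollary}
\begin{proof}
Write $f_i=\ell_i+c_i$, with $\ell_i$ a Lie polynomial and $c_i\in k$.
Let $\mathfrak h$ be the Lie algebra generated by $z_1,\dots,z_d$ and a
central element $\zeta$, subject to $\ell_i+c_i\zeta=0$. Then
$A=k\langle z_1,\dots,z_d\rangle/I$ equals $U(\mathfrak h)/(\zeta-1)$. If
$g\notin I$ then $A\ne0$, so $\zeta\ne0$. By the PBW theorem $\gr A$ is
the symmetric algebra of $\mathfrak h/k\zeta$. Take a full embedding of
$A$, lift the images of the $z_j$ to families of matrices, and choose a
suitable coordinate. This proves the first assertion, and with it the
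``if'' part of the second. The ``only if'' part follows from
subadditivity of rank.
\end{proof}

\section{Affiliated Operators}
\label{aff:sec}

In this section $k=\Ce$. For a $\mathrm{II}_1$ factor $\cN$ with trace
$\tau$, let $\Aff(\cN)$ be the algebra of closed densely defined
operators affiliated with $\cN$. It is a complete Hausdorff topological
algebra in the measure topology \cite{Nelson74}. A basic neighborhood of
$0$ consists of those $z$ with $\|ze\|\le\eta$ for some projection $e$
with $\tau(1-e)\le\eta$. For every $z$ there are projections $e$, of
trace arbitrarily close to $1$, such that $ze$ is bounded.

Kadison and Liu \cite{KL14} asked whether $[p,q]=1$ can be solved in
$\Aff(\cN)$. Thom and Wang \cite{TW26} showed that it can, and indeed
that every element of $\Aff(\cN)$ is a commutator. We also use Nayak's
result \cite{Nayak18} that $[p,q]=1$ in $\Aff(\cN)$ forces $p$ and $q$
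to be invertible. Our reduction to the Heisenberg relation then gives
exact representations.

\begin{theorem} \label{aff:thm}
Let $\cN$ be a $\mathrm{II}_1$ factor. Every complex filtered algebra
$A$ of countable dimension with $\gr A$ admissible embeds in
$\Aff(\cN)$. In particular, every complex Lie algebra of countable
dimension embeds in $\Aff(\cN)$, together with its enveloping algebra.
\end{theorem}

Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. We substitute for
$t$ an injective operator in $\cR$ whose powers decay very fast.

\begin{lemma} \label{subst:lemma}
Every subalgebra $C\subseteq\Aff(\cR)((t))$ of countable dimension
embeds in $\Aff(\cR\,\bar\otimes\,\cR)$.
\end{lemma}
\begin{proof}
Write $X=\sum_iX_it^i$ for $X\in C$, and enumerate a basis of $C$. For
$n\ge1$ consider the finitely many nonzero products $X_iY_j$ with
$i+j=n$ and with $X,Y$ among the first $n$ basis elements. Choose a
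projection $e_n\in\cR$ with $\tau(1-e_n)\le2^{-n}$ such that all the
$X_iY_je_n$ are bounded. Then choose $\varepsilon_n>0$ with
$\varepsilon_n\sum\|X_iY_je_n\|\le2^{-n}$, the sum running over all
these $X,Y,i,j$. It follows that for any $X,Y\in C$ and $\eta>0$ there
is a projection $e$ with $\tau(1-e)\le\eta$ such that all $X_iY_je$ are
bounded and
\begin{equation} \label{sum:eq}
\sum_{i+j\ge1}\varepsilon_{i+j}\|X_iY_je\|<\infty.
\end{equation}
Indeed, take $\bigwedge_{n\ge n_0}e_n$ for large $n_0$, and shrink it
slightly to deal with the finitely many products with $i+j<n_0$.

Realize the second copy of $\cR$ as $L^\infty(\Ze_2)\rtimes\Ze$, where
the canonical unitary $u$ implements addition of $1$ on the $2$-adic
integers. Choose $1\ge\gamma_0\ge\gamma_1\ge\cdots$, all positive, with
$\gamma_l\le\varepsilon_n$ for $2^l\le n<2^{l+1}$. Let $w$ be the
function equal to $\gamma_l$ at the points of valuation $l$, and put
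$T=wu$. For $n\ge0$ we have $T^n=w_nu^n$, where $w_n$ is a product of
$n$ consecutive translates of $w$ and is positive almost everywhere.
Among $2^l$ consecutive points one is divisible by $2^l$. So
$\|T^n\|\le\varepsilon_n$ for $n\ge1$. Also $\|T\|\le1$, and $T$ is
invertible in $\Aff(\cR)$.

By (\ref{sum:eq}) the series $\sum_{i,j}X_iY_j\otimes T^{i+j}$ converges
unconditionally in measure. Taking $Y=1$ we may define
$\Psi(X)=\sum_iX_i\otimes T^i$. Summing the double series over squares
and over triangles gives $\Psi(X)\Psi(Y)=\Psi(XY)$.

Suppose that $\Psi(X)=0$. Choose $c\ge0$ with $X_i=0$ for $i<-c$, and
take $e$ as in (\ref{sum:eq}) for $Y=1$. Multiplying by $e\otimes T^c$
gives the norm convergent relation $\sum_iX_ie\otimes T^{i+c}=0$.
Applying $\mathrm{id}\otimes\tau(\,\cdot\,u^{-i-c})$ we get
$\tau(w_{i+c})X_ie=0$. Since $\tau(e)$ can be arbitrarily close to $1$,
every $X_i$ is $0$.
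\end{proof}

\begin{proof}[Proof of Theorem~\ref{aff:thm}]
Embed $A$ in $(\cE\otimes\cD)((t))$ by Theorem~\ref{filtered:thm}(1).
Write $\cR$ as an infinite tensor product of copies of itself. Embed
$\cE$ in one copy, and choose a solution of $[p,q]=1$ affiliated with
each of the others. This gives a homomorphism
$\cE\otimes\cW_\infty\to\Aff(\cR)$.

We check by induction on the degree that every nonzero $f\in P$ becomes
invertible. If $f$ is not constant, choose $i$ with
$g=\partial f/\partial x_i\ne0$. Then $g$ is invertible and
$[g^{-1}\partial_i^{(1)},f]=1$, so $f$ is invertible by Nayak's result.

Hence the homomorphism extends to $\cE\otimes\cD$. The extension is
injective by Lemma~\ref{simple:lemma} below. So $A$ embeds in
$\Aff(\cR)((t))$, and by Lemma~\ref{subst:lemma} in
$\Aff(\cR\,\bar\otimes\,\cR)$. Finally $\cR\,\bar\otimes\,\cR\cong\cR$
is a subfactor of $\cN$.
\end{proof}

\section{Asymptotic Representations in the Rank Metric}
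\label{asym:sec}

It remains to prove Theorem~\ref{asym:thm}. The field $k$ is again
arbitrary. Fix a matricial algebra $\cE=\bigcup_mM_{r_m}(k)$ and a free
ultrafilter $\omega$ on $\Ne$. We truncate twice, first in the variables
$x_i$ and then in $t$. The first step is a F{\o}lner argument, as for
amenable algebras in \cite{AP17}.

\begin{lemma} \label{simple:lemma}
The algebra $\cE\otimes\cD$ is simple.
\end{lemma}
\begin{proof}
Let $b=\sum_\beta b_\beta\partial^{(\beta)}\ne0$, with
$b_\beta\in\cE\otimes F$. Choose $\beta$ with $b_\beta\ne0$ and $|\beta|$
maximal. By (\ref{delta:eq}), applying $\prod_i\delta_i^{\beta_i}$ to $b$
gives $\pm b_\beta$. So the ideal generated by $b$ contains a nonzero
element of some $M_{r_m}(F)$, and hence contains $1$.
\end{proof}

\begin{lemma} \label{Folner:lemma}
The algebra $\cE\otimes\cD$ embeds in a rank ultraproduct $\cM$ along
$\omega$.
\end{lemma}
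\begin{proof}
For $w\in\cW$ let $\phi_m(w)\in M_m(k)$ be the corner of the matrix of
$w$ corresponding to $1,x,\dots,x^{m-1}$. Then $\phi_m$ is linear and
unital. If $w'$ raises degrees by at most $a\ge0$, then
$\phi_m(ww')-\phi_m(w)\phi_m(w')$ kills $x^n$ for $n<m-a$. So it has
normalized rank at most $a/m$.

Define $\varphi_m=\mathrm{id}\otimes\phi_m^{\otimes m}$ on
$M_{r_m}(k)\otimes\cW^{\otimes m}$. An element of $\cE\otimes\cW_\infty$
lies in the domain of $\varphi_m$ for all large $m$, and involves a
fixed finite number of tensor factors. Applying the above estimate in
one factor at a time, we get
\[
\rk(\varphi_m(bb')-\varphi_m(b)\varphi_m(b'))=O(1/m)
\]
for each pair $b,b'$. Thus the $\varphi_m$ define a homomorphism
$\varphi$ from $\cE\otimes\cW_\infty$ to a rank ultraproduct $\cM$.

Let $0\ne f\in k[x_1,\dots,x_d]$. For large $m$, the matrix
$\varphi_m(f)$ is the tensor product of an identity matrix with
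multiplication by $f$ on $k[x_1,\dots,x_d]/(x_1^m,\dots,x_d^m)$. The
latter is injective on the polynomials of degree less than $m-\deg f$ in
each variable. So $\rk\varphi_m(f)\ge(1-(\deg f)/m)^d$, and $\varphi(f)$
is invertible. By the universal property of Ore localization, $\varphi$
extends from $\cW_\infty$ to $\cD$, and the image still commutes with
$\varphi(\cE)$. The resulting homomorphism on $\cE\otimes\cD$ is
injective by Lemma~\ref{simple:lemma}.
\end{proof}

\begin{lemma} \label{Toeplitz:lemma}
If $\cM$ is a rank ultraproduct along $\omega$, then $\cM((t))$ embeds
in a rank ultraproduct with index set $\Ne\times\Ne$.
\end{lemma}
\begin{proof}
Choose a unital linear lifting $a\mapsto(a^{(m)})_m$ from $\cM$ to
$\prod_mM_{n_m}(k)$. For $X=\sum_iX_it^i$ form the block Toeplitz matrix
\[
\Phi_{N,m}(X)=\big(X_{i-j}^{(m)}\big)_{0\le i,j<N}\in M_{Nn_m}(k).
\]
Each $\Phi_{N,m}$ is linear and unital.

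Let $X,Y\in\cM((t))$, and choose $c\ge0$ with $X_i=Y_i=0$ for $i<-c$. In
the sum $(XY)_{i-j}=\sum_{l\in\Ze}X_{i-l}Y_{l-j}$ only the terms with
$j-c\le l\le i+c$ can be nonzero. When $j\ge c$ and $i<N-c$, all of them
have $0\le l<N$. So for such $i,j$ the $(i,j)$ blocks of
$\Phi_{N,m}(XY)-\Phi_{N,m}(X)\Phi_{N,m}(Y)$ form a sequence in $m$ that
represents $0$ in $\cM$. The other blocks lie in $c$ block rows and $c$
block columns. Hence for each $N$
\begin{equation} \label{mult:eq}
\lim_{m\to\omega}\rk\big(\Phi_{N,m}(XY)-\Phi_{N,m}(X)\Phi_{N,m}(Y)\big)
\le 2c/N.
\end{equation}

Next let $X_v$ be the lowest nonzero coefficient of $X$, and let $N>|v|$.
Let $J$ be the set of $j$ such that both $j$ and $j+v$ lie in
$\{0,\dots,N-1\}$. The submatrix of $\Phi_{N,m}(X)$ with block rows $J+v$
and block columns $J$ is block triangular, with $N-|v|$ diagonal blocks
equal to $X_v^{(m)}$. Therefore
\begin{equation} \label{lower:eq}
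\lim_{m\to\omega}\rk\Phi_{N,m}(X)\ge(1-|v|/N)\rk(X_v).
\end{equation}

Let $\omega'$ be the ultrafilter on $\Ne\times\Ne$ whose limit is
$\lim_{N\to\omega}\lim_{m\to\omega}$. By (\ref{mult:eq}) the maps
$\Phi_{N,m}$ define a homomorphism into the rank ultraproduct along
$\omega'$. By (\ref{lower:eq}) the image of $X$ has rank at least
$\rk(X_v)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asym:thm}]
Applying Lemma~\ref{Folner:lemma} to each coefficient embeds
$(\cE\otimes\cD)((t))$ in $\cM((t))$. Compose this with the embedding of
Lemma~\ref{Toeplitz:lemma}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP17} G. Arzhantseva and L. P\u{a}unescu, Linear sofic groups
and algebras, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017),
2285--2310.

\bibitem{Cinel22} C. Cinel, Sofic Lie algebras, arXiv:2202.13025.

\bibitem{Cohn61} P. M. Cohn, On the embedding of rings in skew fields,
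\emph{Proc. London Math. Soc.} (3) \textbf{11} (1961), 511--530.

\bibitem{DMSS07} N. Durov, S. Meljanac, A. Samsarov and Z. \v{S}koda, A
universal formula for representing Lie algebra generators as formal
power series with coefficients in the Weyl algebra, \emph{J. Algebra}
\textbf{309} (2007), 318--359.

\bibitem{Elek15} G. Elek, Infinite dimensional representations of finite
dimensional algebras and amenability, arXiv:1512.03959.

\bibitem{Fedosov94} B. V. Fedosov, A simple geometrical construction of
deformation quantization, \emph{J. Differential Geom.} \textbf{40}
(1994), 213--238.

\bibitem{Gerstenhaber64} M. Gerstenhaber, On the deformation of rings
and algebras, \emph{Ann. of Math.} (2) \textbf{79} (1964), 59--103.

\bibitem{Greenfeld22} B. Greenfeld, Stable finiteness does not imply
linear soficity, arXiv:2210.11650.

\bibitem{Gromov99} M. Gromov, Endomorphisms of symbolic algebraic
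varieties, \emph{J. Eur. Math. Soc.} \textbf{1} (1999), 109--197.

\bibitem{KL14} R. V. Kadison and Z. Liu, The Heisenberg relation --
mathematical formulations, \emph{SIGMA} \textbf{10} (2014), Paper 009.

\bibitem{Li03} H. Li, Strict quantizations of almost Poisson manifolds,
arXiv:math/0303078.

\bibitem{Lichtman95} A. I. Lichtman, Valuation methods in division
rings, \emph{J. Algebra} \textbf{177} (1995), 870--898.

\bibitem{Nayak18} S. Nayak, Matrix algebras over algebras of unbounded
operators, arXiv:1812.06872.

\bibitem{Nelson74} E. Nelson, Notes on non-commutative integration,
\emph{J. Funct. Anal.} \textbf{15} (1974), 103--116.

\bibitem{TW26} A. Thom and J. Wang, Commutators in continuous regular
rings, arXiv:2609.23510.

\bibitem{Volcic24} J. Vol\v{c}i\v{c}, Dimension-free matricial
Nullstellens\"atze for noncommutative polynomials, arXiv:2403.06270.

\bibitem{Weiss00} B. Weiss, Sofic groups and dynamical systems,
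\emph{Sankhy\={a} Ser. A} \textbf{62} (2000), 350--359.

\bibitem{YY26} S. Yan and J. Yang, On a rank Nullstellensatz conjecture
for noncommutative polynomials, arXiv:2610.01804.

\end{thebibliography}

\end{document}
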